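\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\dd}{\mathfrak d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\hM}{\widehat M}

\title{Straight Projective Structures and the Hitchin Component}
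\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we identify the Hitchin component of $PSL(d,\R)$, for every $d\geq5$, with the moduli space of real projective structures on a closed manifold in which a fixed web of hypersurfaces is straight. For even $d$ the manifold is the one constructed by Guichard and Wienhard, and this characterizes their structures. For odd $d$ it is $T^1S\times\Sph^{d-4}$. In order to prove this, we show that a representation is Hitchin if and only if its action on the whole projective space is topologically conjugate to a Fuchsian action.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Higher Teichm\"uller theory}

Let $S$ be a closed oriented surface of genus at least $2$, and let $\Gamma=\pi_1(S)$. A hyperbolic metric realizes $\Gamma$ as a subgroup of $PSL(2,\R)$. Composing with the irreducible representation gives a \emph{Fuchsian} representation $\rho_0:\Gamma\to PSL(d,\R)$. The continuous deformations of $\rho_0$ in $PSL(d,\R)$, and their conjugates under $PGL(d,\R)$, are the \emph{Hitchin representations}. Their conjugacy classes form the \emph{Hitchin component} $\Hit_d(S)$. Hitchin \cite{Hit} proved that it is a cell, and Labourie \cite{Lab} that its elements are Anosov. Their Anosov deformations in $PSL(d,\C)$ are called \emph{quasi-Hitchin}.

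\subsection{Geometric structures}

Teichm\"uller space is the moduli space of hyperbolic structures on $S$. The corresponding problem in higher rank goes back to \cite{Hit}.

\begin{question}\label{q}
Which geometric structures does $\Hit_d(S)$ parametrize, and by which geometric property can they be recognized?
\end{question}

This question is posed for general $d$ by Guichard--Wienhard \cite[Introduction]{GW08} and by Wienhard \cite[Sec.~5]{Wie}. It is the real case of Questions 1.1 and 1.4 of Alessandrini--Davalo--Li \cite{ADL}.

For $d=3$ the answer is given by convex projective structures on $S$ (Choi--Goldman \cite{CG}), and also by concave foliated flag structures (Nolte--Riestenberg \cite{NR}). For $d=4$ it is given by properly convex foliated projective structures on $T^1S$ \cite{GW08}. There are related descriptions for groups of rank two \cite{Bar,CTT,DE} and for maximal representations \cite{Dav}.

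For $d\geq5$, as far as we know, no characterization has been found. When $d=2n$, Guichard--Wienhard \cite{GW12} associated to each Hitchin representation a projective structure on a closed manifold $M_\R$, the quotient of a domain of discontinuity. These structures fill one component of the deformation space. The manifold is a bundle over $S$ with fiber $T^1\RP^{n-1}$ \cite{ADL} (see also \cite{AMTW}), and near the Fuchsian locus the fibers can be taken to be standard Stiefel manifolds \cite{ADL}. That property does not single out the Hitchin structures, since diagonal representations give structures of the same kind on the same manifold \cite[Sec.~9]{ADL}. For $d\equiv3 \pmod 4$, closed projective manifolds with Hitchin holonomy appear in Stecker--Treib \cite{ST}.

\subsection{Our results}

We answer Question \ref{q} for all $d\geq5$. View $\RP^{d-1}$ as the space of nonzero real binary forms of degree $d-1$, up to scale. For $t\in\RP^1$, let $H_t$ be the hyperplane of forms vanishing at $t$. Set
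\begin{align*}
\hM&=\{P\mid P\text{ has no real root of multiplicity}\geq d/2\}&&(d\text{ even}),\\
\hM&=\left\{(t,P)\ \middle|\ \begin{array}{l}t\text{ is a simple real root of }P,\\ P\text{ has no root of multiplicity }d-2\end{array}\right\}&&(d\text{ odd}).
\end{align*}
Let $\delta:\hM\to\RP^{d-1}$ be the map that returns $P$. The quotient $M_d=\Gamma\backslash\hM$ is a closed manifold. It is $M_\R$ for even $d$, and $T^1S\times\Sph^{d-4}$ for odd $d$. We denote by $p:\pi_1(M_d)\to\Gamma$ the natural surjection.

The hypersurfaces $W_t=\delta^{-1}(H_t)$ are the \emph{walls}. They form a $\Gamma$-invariant web, with one wall through a point for each of its real roots.

\begin{df}\label{df:straight}
A real projective structure on $M_d$ is \emph{straight} if, for every $t$, its developing map sends the preimage of $W_t$ in the universal covering into a hyperplane.
\end{df}

As in \cite{GW08}, projective charts are only required to be homeomorphisms. Two straight structures are \emph{equivalent} if they are isomorphic by a map that lifts to a $\Gamma$-equivariant homeomorphism of $\hM$ preserving each wall. The set $\mathcal S_d(S)$ of equivalence classes carries the topology induced by locally uniform convergence of developing maps.

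\begin{thm}\label{thm:A}
Let $d\geq5$. The holonomy of every straight projective structure on $M_d$ is $\rho\circ p$ for a Hitchin representation $\rho$. The resulting map
\[\mathrm{hol}:\mathcal S_d(S)\ \longrightarrow\ \Hit_d(S)\]
is a homeomorphism. For even $d$, the straight structure with holonomy $\rho\circ p$ is isomorphic to the one that Guichard and Wienhard associate to $\rho$.
\end{thm}

In the text, this is proved in Proposition \ref{prop:exist} and Theorems \ref{thm:hol} and \ref{thm:unique}. The definition makes no assumption of convexity, of injectivity of the developing map, or on the holonomy. For even $d$, straightness is a local condition, and it can be tested on a single wall (Lemma \ref{lem:local}). This gives the following statement.

\begin{cor}\label{cor:A}
Let $d=2n\geq6$, and let $W\looparrowright M_\R$ be the immersed hypersurface given by the wall $W_0$. A projective structure on $M_\R$ is isomorphic to the Guichard--Wienhard structure of a Hitchin representation if and only if, after a homeomorphism of $M_\R$, the hypersurface $W$ is totally geodesic.
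\end{cor}

For odd $d$ the walls are disconnected, and Definition \ref{df:straight} asks that the components of a wall develop into the same hyperplane.

That every Hitchin representation admits a straight structure comes from our second result. It is the analog in higher rank of the description of Fuchsian and quasi-Fuchsian groups by topological conjugacy.

\begin{thm}\label{thm:B}
Let $d\geq2$. For a representation $\rho:\Gamma\to PGL(d,\R)$, the following are equivalent.
\begin{enumerate}
\item $\rho$ is Hitchin.
\item The actions of $\rho$ and $\rho_0$ on $\RP^{d-1}$ are topologically conjugate.
\item The actions of $\rho$ and $\rho_0$ on $\CP^{d-1}$ are topologically conjugate.
\end{enumerate}
Moreover, \textup{(3)} holds for all representations in a neighborhood of the Hitchin representations in $\Hom(\Gamma,PSL(d,\C))$.
\end{thm}

This is proved in Theorems \ref{thm:stability} and \ref{thm:conj}. Stability was known separately on the limit set, see Sullivan \cite{Sul} and Kapovich--Kim--Lee \cite{KKL}, and on cocompact domains of discontinuity \cite{GW12}. Theorem \ref{thm:B} concerns all of projective space. The closest earlier result we know is due to Shapiro \cite{Sha}: for any two smooth closed convex curves in $\RP^{d-1}$, a homeomorphism of $\RP^{d-1}$ takes one discriminant to the other. No group action is involved there.

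We do not characterize the structures of all quasi-Hitchin representations. We also do not address the conjecture in \cite[Sec.~7]{ADL} about standard Stiefel fibers.

\subsection{Our methods}

To construct the conjugacy, we integrate an equivariant vector field along a path of representations. The Frenet property of the limit curve plays the role of the strong transversality condition of hyperbolic dynamics. We use it to prove a linear shadowing property for the whole group, by a compactness argument on trees in the spirit of Ma\~n\'e \cite{Man}. A weighted least squares problem then selects a continuous vector field. This field is Lipschitz for the dynamical metric introduced by Robbin \cite{Rob}, which is enough for it to have a flow.

To recognize the holonomy of a straight structure, we follow the plan of \cite{GW08}: we produce an equivariant convex curve and apply a theorem of Guichard \cite{Gui}. Here convexity is forced by the incidences of the walls. Finally, we determine the developing map by showing that it creates no new real roots.

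\subsection{Organization of the paper}

In Section \ref{sec:hitchin} we collect the properties of Hitchin representations that we use. In Section \ref{sec:models} we describe $M_d$ and its walls. In Section \ref{sec:conj} we prove Theorem \ref{thm:B}. In Section \ref{sec:hol} we construct straight structures and determine their holonomy. In Section \ref{sec:dev} we prove that the holonomy determines the structure.

\section{Hitchin representations}\label{sec:hitchin}

Let $\K=\R$ or $\C$, and $V=\K^d$ with its standard norm. For $\K=\C$, real subspaces are replaced by their complexifications. We identify $\partial_\infty\Gamma$ with $\RP^1$, and we write $\gamma^\pm$ for the attracting and repelling points of $\gamma\neq1$. When the representation is clear, we write $\gamma$ for $\rho(\gamma)$.

\subsection{Divisors}

A \emph{divisor} is a finite sum $D=\sum m_it_i$, with distinct $t_i\in\RP^1$ and integers $m_i\geq0$. Divisors of a given degree $\sum m_i$ form a symmetric power of the circle. A divisor is \emph{simple} if all $m_i\leq1$.

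\begin{thm}[Labourie \cite{Lab}, Guichard \cite{Gui}]\label{thm:LG}\
\begin{enumerate}
\item A Hitchin representation $\rho$ is irreducible, and it has a continuous equivariant curve of full flags $\xi=(\xi^1,\dots,\xi^{d-1})$. For $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ have distinct moduli and $\xi(\gamma^+)$ is its attracting flag. For $\deg D\leq d$, the subspace
\[V_D=\bigcap\nolimits_i\xi^{d-m_i}(t_i)\]
has codimension $\deg D$ and depends continuously on $D$.
\item A representation in $PSL(d,\R)$ is Hitchin if it has a continuous equivariant curve in $\RP^{d-1}$ any $d$ points of which are linearly independent.
\end{enumerate}
\end{thm}

Here $\xi^0=0$ and $\xi^d=V$. The statement about $V_D$ is the Frenet property of the dual representation, which is also Hitchin.

We write $H^\rho_t=\PP(\xi^{d-1}(t))$. For $P\in\PP(V)$, let $\dv P$ be the largest divisor $D$ with $P\in\PP(V_D)$. It has degree at most $d-1$. For $\rho_0$ we have $H_t^{\rho_0}=H_t$, and $\dv P$ is the divisor of real roots of the form $P$.

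\begin{lem}\label{lem:guichard}
Let $\rho:\Gamma\to PGL(d,\R)$, and let $\eta(t)$ be a continuous equivariant family of hyperplanes, any $d$ of which have no common point. Then $\rho$ is Hitchin and $\eta(t)=H_t^\rho$.
\end{lem}

\begin{proof}
Lift $\eta$ to a continuous curve $\tilde\eta$ of nonzero linear forms, defined on the universal covering $\R$ of $\RP^1=\R/\mathbb Z$. The determinant of $\tilde\eta(t_1),\dots,\tilde\eta(t_d)$ has constant sign for $t_1<\dots<t_d<t_1+1$. Since $\Gamma$ preserves the orientation of the circle, a suitable matrix representing $\rho(\gamma)$ has positive determinant. Thus $\rho$ takes values in $PSL(d,\R)$, and Theorem \ref{thm:LG}(2) applies to its dual.

For $t\neq\gamma^-$ we have $\gamma^k\eta(t)\to\eta(\gamma^+)$. These $\eta(t)$ span the dual space, so for one of them the limit is the attracting hyperplane $H^\rho_{\gamma^+}$. The points $\gamma^+$ are dense, hence $\eta=H^\rho$.
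\end{proof}

\begin{lem}\label{lem:contraction}
Let $\rho$ be Hitchin, and let $L$ be a compact subset of $\{P\in\PP(V)\mid\dv P=D\}$. As $\gamma\to\infty$, the diameter of $\gamma L$ tends to $0$, and so does the differential of $\gamma|_{\PP(V_D)}$ at the points of $L$.
\end{lem}

\begin{proof}
We may assume $k=d-1-\deg D\geq1$. Let $\gamma_j\to\infty$. After passing to a subsequence, there are $a,b\in\RP^1$ with $\gamma_jy\to a$ for $y\neq b$, and $\gamma_j^{-1}y\to b$ for $y\neq a$. We may also assume that $\gamma_jD\to D'$, and that the linear maps $\gamma_j|_{V_D}$, rescaled to norm one, converge to $\Lambda\neq0$.

Choose distinct points $y_0,\dots,y_k$, different from $b$ and from the points of $D$, and let $E=\sum y_i$. The line $V_{D+E-y_i}$ lies in $V_{y_l}$ exactly when $l\neq i$, so these $k+1$ lines span $V_D$. Their images under $\gamma_j$ all converge to the line $V_{D'+ka}$, which is therefore the image of $\Lambda$.

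For $y\neq a$, the map $\gamma_j$ sends $V_{D+\gamma_j^{-1}y}$ to $V_{\gamma_jD+y}$. Hence
\[\Lambda(V_{D+b})\subset V_{D'+y}\cap V_{D'+ka}=V_{D'+y+ka}=0.\]
So $\Lambda$ has rank one and kernel $V_{D+b}$. As $L$ misses $\PP(V_{D+b})$, the maps $\gamma_j|_{\PP(V_D)}$ converge to a constant near $L$ in the $C^1$ topology.
\end{proof}

\subsection{The Anosov property}\label{sec:anosov}

Fix a finite symmetric generating set $\Sigma$. We use the Cayley graph whose edges join $\gamma$ to $a\gamma$, for $a\in\Sigma$. An edge path $(\gamma_k)$ is a \emph{$\lambda$-geodesic} if the distance from $\gamma_k$ to $\gamma_l$ is at least $|k-l|-\lambda$. An infinite one \emph{tends to} $t$ if $\gamma_k^{-1}\to t$.

A Hitchin representation $\rho_*$ is Anosov for the Borel subgroup, and this holds with uniform constants for nearby representations \cite{Lab,GW12,BPS}. We use this in the following form. Given $\lambda$, there are a neighborhood of $\rho_*$ in $\Hom(\Gamma,PSL(d,\K))$ and constants $C,c>0$ such that each $\rho$ in this neighborhood and each $\lambda$-geodesic admit a basis $e_1,\dots,e_d$ of $V$ with these properties.
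\begin{itemize}
\item[(A1)] $|\gamma_k\sum w_ie_i|\geq C^{-1}\max_i|w_i|\,|\gamma_ke_i|$ for all $k$ and all $w_i\in\K$.
\item[(A2)] $\dfrac{|\gamma_le_{i+1}|}{|\gamma_le_i|}\geq C^{-1}e^{c(l-k)}\dfrac{|\gamma_ke_{i+1}|}{|\gamma_ke_i|}$ for $l\geq k$.
\item[(A3)] If $\rho=\rho_*$ and the path tends to $t$, then $e_1,\dots,e_j$ span $\xi^j(t)$.
\end{itemize}
Indeed, for $o\in\HH^2$ the points $\gamma_k^{-1}o$ follow a geodesic of $\HH^2$ at bounded distance. The $e_i$ span the lines of the Anosov splitting over that geodesic.

\section{Geometric structures}\label{sec:models}

In this section $d\geq5$. We will use invariance of domain freely. We will also use that a closed subset of dimension at most $k-2$ does not disconnect a connected $k$-manifold \cite[Ch.~IV]{HW}.

\subsection{The even case}

Let $d=2n$. For a Hitchin representation $\rho$, the group $\Gamma$ acts freely, properly and cocompactly on
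\[\Omega_\rho=\RP^{d-1}\setminus\bigcup\nolimits_t\PP(\xi^n(t))\]
by \cite{GW12}. The quotient is the Guichard--Wienhard structure. The domain $\Omega_\rho$ consists of the points whose divisor has all multiplicities less than $n$, so $\hM=\Omega_{\rho_0}$. We denote its complement by $K$.

The domain $\hM$ is diffeomorphic to $\HH^2\times T^1\RP^{n-1}$. It is connected, and its fundamental group is cyclic, of order $4$ if $n=3$ and of order $2$ otherwise \cite[Secs.~8 and 10]{ADL}.

A wall is \emph{totally geodesic} for a projective structure if the charts send it locally into hyperplanes.

\begin{lem}\label{lem:local}
For even $d\geq6$, a projective structure on $M_d$ is straight if and only if one wall is totally geodesic.
\end{lem}

\begin{proof}
Suppose that $W_t=H_t\setminus K$ is totally geodesic. The set $K\cap H_t$ has codimension $n-1\geq2$ in $H_t$, so $W_t$ is connected. It contains the projective line of all multiples of a form of degree $d-2$ with distinct real roots, one of which is $t$. This line is homotopically nontrivial in $\RP^{d-1}$, hence it generates the cyclic $2$-group $\pi_1(\hM)$. So the preimage of $W_t$ in the universal covering is connected, and it develops into a single hyperplane.

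By equivariance, the same holds for $W_{\gamma t}$. Every $s\in\RP^1$ is a limit of points $\gamma_jt$, and every point of $W_s$ is then a limit of points of $W_{\gamma_jt}$. Any limit of the corresponding hyperplanes contains the image of $W_s$. The converse is clear.
\end{proof}

\subsection{The odd case}

\begin{lem}\label{lem:odd}
For odd $d\geq5$, the map $\delta$ is a local diffeomorphism, and $\hM$ is equivariantly diffeomorphic to $PSL(2,\R)\times\Sph^{d-4}$. In particular, $M_d\cong T^1S\times\Sph^{d-4}$.
\end{lem}

\begin{proof}
The first claim holds because $t$ is a simple root. The group $PSL(2,\R)$ is transitive on the values of $t$. The fiber over $t=\infty$ consists of the monic polynomials of degree $e=d-2$ in one variable that are not $e$-th powers. The stabilizer of $\infty$ acts on it by translations and positive dilations. Each such polynomial is obtained, by a unique element of the stabilizer, from a unique
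\[x^e+a_2x^{e-2}+\dots+a_e\qquad\text{with}\qquad a_2^2+\dots+a_e^2=1.\qedhere\]
\end{proof}

\section{Construction of the conjugacy}\label{sec:conj}

\subsection{General strategy}

Fix a Hitchin representation $\rho_*$ and a compact neighborhood $\U$ of it in $\Hom(\Gamma,PSL(d,\K))$, which we will shrink a few times. Give $\PP(V)$ the Fubini--Study metric, and embed it isometrically in a Euclidean space. We can then subtract points, and tangent vectors at different points.

Let $Z$ be the compact space of triples $z=(\rho,u,P)$, where $\rho\in\U$, $P\in\PP(V)$, and $u:\Gamma\to\mathfrak{sl}(d,\K)$ is a cocycle for $\mathrm{Ad}\,\rho$ with $|u(a)|\leq1$ for $a\in\Sigma$. Let $\Gamma$ act on $Z$ by $\gamma z=(\rho,u,\rho(\gamma)P)$. Write $T_z=T_P\PP(V)$, and let $\Pi_z$ be the orthogonal projection onto $T_z$.

The differential of $\rho(\gamma)$ sends $v\in T_z$ to $\gamma v\in T_{\gamma z}$, and $\omega\in T_z^*$ to $\gamma\omega\in T^*_{\gamma z}$. There is also an affine action
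\[\gamma*v=\gamma v+u(\gamma)_{\rho(\gamma)P},\]
where $u(\gamma)$ is regarded as a vector field on $\PP(V)$. If $\rho_s$ is a path of representations and $u_s(\gamma)=\dot\rho_s(\gamma)\rho_s(\gamma)^{-1}$, then every $C^1$ path $P_s$ satisfies
\begin{equation}\label{eq:derivative}
\tfrac{d}{ds}\big(\rho_s(\gamma)P_s\big)=\gamma*\dot P_s .
\end{equation}

We will construct a vector field $X(z)\in T_z$ that is equivariant for the affine action, and then integrate it. Below, $c$ denotes a positive constant that does not depend on $z$ and may change from line to line.

\subsection{Transversality and shadowing}

\begin{lem}\label{lem:ray}
Let $z=(\rho_*,u,P)$, let $(\gamma_k)$ be a $\lambda$-geodesic tending to $t$, and let $m\geq0$ be the multiplicity of $t$ in $\dv P$. If $v\in T_z$ is tangent to $\PP(V_{mt})$, then $|\gamma_kv|\to0$. Otherwise $|\gamma_kv|\to\infty$.
\end{lem}

\begin{proof}
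Put $j=d-m$. By (A3), $P$ is spanned by a vector $x=e_j+\sum_{i<j}x_ie_i$, and $|\gamma_kx|$ is comparable to $|\gamma_ke_j|$. Represent $v$ by $w=\sum w_ie_i$ with $w_j=0$, so that
\[|\gamma_kv|=|\gamma_kx\wedge\gamma_kw|\,/\,|\gamma_kx|^2.\]
The vector $v$ is tangent to $\PP(\xi^j(t))$ exactly when $w_i=0$ for all $i>j$. In that case $|\gamma_kv|\to0$ by (A2). If instead $w_i\neq0$ for some $i>j$, then $x\wedge w$ has a nonzero coefficient on $e_j\wedge e_i$. By (A1), $|\gamma_kv|$ is at least a constant times $|\gamma_ke_i|/|\gamma_ke_j|$, which tends to infinity.
\end{proof}

\begin{lem}\label{lem:sum}
Given $\lambda$, if $\U$ is small enough, then for every $z\in Z$, every $\omega\in T_z^*$ and every finite $\lambda$-geodesic,
\[\sum\nolimits_k|\gamma_k\omega|\leq c\max\nolimits_k|\gamma_k\omega|.\]
\end{lem}

\begin{proof}
Write $\omega=x\otimes\varphi$, where $x$ spans $P$ and $\varphi\in V^*$ vanishes on $x$. Use the basis $(e_i)$ and its dual. By (A1), $|\gamma_k\omega|$ is uniformly comparable to the largest of the numbers
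\[r_{ij}(k)=|x_i|\,|\varphi_j|\,|\gamma_ke_i|/|\gamma_ke_j|.\]
Choose $i$ with $r_{ii}$ maximal. Since $\sum x_l\varphi_l=0$, some $j\neq i$ has $r_{jj}\geq r_{ii}/(d-1)$. As $r_{ij}r_{ji}=r_{ii}r_{jj}$, the diagonal terms are bounded by a constant times the largest off-diagonal term. By (A2), each off-diagonal term increases or decreases exponentially in $k$. So its sum is at most a constant times its maximum.
\end{proof}

\begin{prop}\label{prop:shadow}
If $\U$ is small enough, there is a constant $C_0$ with the following property. Let $z\in Z$, and let $\sigma(\gamma)\in T_{\gamma z}$ satisfy
\[|\sigma(a\gamma)-a\,\sigma(\gamma)|\leq\varepsilon\qquad\text{for all }\gamma\in\Gamma,\ a\in\Sigma.\]
Then some $v\in T_z$ satisfies $|\sigma(\gamma)-\gamma v|\leq C_0\varepsilon$ for all $\gamma$. The same holds for the affine action.
\end{prop}

\begin{proof}
The affine statement follows from the linear one, applied to $\sigma(\gamma)-\gamma*0$. The proof of the linear statement has three steps.

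\smallskip\noindent\emph{Step 1.}
Each $\gamma$ confines $v$ to a compact convex subset of $T_z$, a space of real dimension at most $2d-2$. By Helly's theorem, it suffices to satisfy the conditions for any $N=2d-1$ elements $\gamma_1,\dots,\gamma_N$. Put $F(\gamma)=\gamma^{-1}\sigma(\gamma)\in T_z$. By the Hahn--Banach theorem, it suffices to prove that
\begin{equation}\label{eq:dual}
\Big|\sum\nolimits_i\omega_i(F(\gamma_i))\Big|\leq C_0\,\varepsilon\sum\nolimits_i|\gamma_i\omega_i|
\end{equation}
whenever $\omega_1,\dots,\omega_N\in T_z^*$ have sum zero.

\smallskip\noindent\emph{Step 2.}
The Cayley graph is hyperbolic. Hence there is $\lambda$, depending only on the graph and on $N$, such that any $N$ vertices are spanned by a subtree all of whose arcs are $\lambda$-geodesics \cite[Sec.~6]{Bow}. Let $\T$ be such a tree for $\gamma_1,\dots,\gamma_N$.

For an oriented edge $e$ of $\T$, going from $e^-$ to $e^+$, let $\omega_e$ be the sum of the $\omega_i$ for which $\gamma_i$ lies on the side of $e^+$. Reversing $e$ changes the sign of $\omega_e$. Let $\mu$ be the maximum of $|e^-\omega_e|$ over all oriented edges. Choosing one orientation for each edge, we have
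\[\sum\nolimits_i\omega_i(F(\gamma_i))=\sum\nolimits_e\omega_e\big(F(e^+)-F(e^-)\big).\]
The term indexed by $e$ has modulus at most $\varepsilon|e^+\omega_e|$. The tree is a union of at most $2N$ arcs along which $\omega_e$ is constant. By Lemma \ref{lem:sum}, the left side of \eqref{eq:dual} is at most $c\varepsilon\mu$.

\smallskip\noindent\emph{Step 3.}
It remains to show that $\mu\leq c\sum|\gamma_i\omega_i|$ if $\U$ is small enough. Otherwise there is a sequence of such configurations, with representations converging to $\rho_*$, with $\mu=1$, and with $\sum|\gamma_i\omega_i|\to0$. Replacing $z,\gamma_i,\omega_i$ by $yz,\gamma_iy^{-1},y\omega_i$ for a suitable $y\in\Gamma$, we may assume that $\mu$ is attained on an edge starting at $1$.

Pass to a subsequence along which the points $z$ converge to some $(\rho_*,u,P)$, the trees stabilize in every ball, and $\omega_e$ converges for each edge of the limit. The limit $\T_\infty$ is a tree whose arcs are $\lambda$-geodesics, and it has at most $N$ branch vertices. Its covectors $\omega_e$ are not all zero, and they satisfy $|e^-\omega_e|\leq1$. Since $\sum|\gamma_i\omega_i|\to0$, the covectors on the edges leaving any vertex add up to zero.

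Thus $\T_\infty$ is a finite tree with finitely many rays attached, and these rays tend to distinct points $t_\alpha$. On each ray, oriented outwards, $\omega_e$ is a constant $\theta_\alpha$. We have $\sum\theta_\alpha=0$, and each $\omega_e$ is the sum of the $\theta_\alpha$ lying beyond $e$.

Let $m_\alpha$ be the multiplicity of $t_\alpha$ in $\dv P$. The covector $\theta_\alpha$ stays bounded along its ray. By Lemma \ref{lem:ray}, it vanishes on the tangent space to $\PP(V_{m_\alpha t_\alpha})$. By Theorem \ref{thm:LG}(1), the intersection of these subspaces has codimension $\sum m_\alpha$, so their conormal spaces at $P$ are in direct sum. Hence all $\theta_\alpha$ vanish, and so do all $\omega_e$. This is a contradiction.
\end{proof}

\subsection{Bounded vectors}

For $v\in T_z$ put $\|v\|=\sup_\gamma|\gamma v|$, and define
\[B_z=\{v\in T_z\mid\|v\|<\infty\},\qquad\kappa(z)=\max\{|v|\mid v\in B_z,\ \|v\|\leq1\}.\]
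Note that $|\gamma v|\leq\kappa(\gamma z)\|v\|$ for $v\in B_z$. We say that $v$ \emph{decays} if $|\gamma v|\to0$ as $\gamma\to\infty$.

If $z=(\rho_*,u,P)$, then every $v\in B_z$ decays. Indeed, $v$ is tangent to $\PP(V_{\dv P})$ by Lemma \ref{lem:ray}, and Lemma \ref{lem:contraction} applies.

\begin{lem}\label{lem:transplant}
There is a constant $C_1\geq1$ with the following property. If $v\in B_z$ and $\limsup_{\gamma\to\infty}|\gamma v|<\varepsilon$, then for every $z'$ close enough to $z$ there is $v'\in B_{z'}$ with $\sup_\gamma|\gamma v'-\gamma v|\leq C_1\varepsilon$.
\end{lem}

\begin{proof}
Choose a finite set $F\subset\Gamma$ outside which $|\gamma v|<\varepsilon$. Put $\sigma(\gamma)=\Pi_{\gamma z'}(\gamma v)$ for $\gamma\in F$, and $\sigma(\gamma)=0$ otherwise. For $z'=z$ we have $|\sigma(a\gamma)-a\sigma(\gamma)|\leq c\varepsilon$, and only finitely many of these differences involve $F$. So for $z'$ near $z$ they are all at most $2c\varepsilon$, and also $|\sigma(\gamma)-\gamma v|\leq\varepsilon$ for all $\gamma$. Apply Proposition \ref{prop:shadow} at $z'$.
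\end{proof}

In particular, if $v\in B_z$ decays and $z_j\to z$, there are $v_j\in B_{z_j}$ with
\begin{equation}\label{eq:approx}
\sup\nolimits_\gamma|\gamma v_j-\gamma v|\longrightarrow0 .
\end{equation}

\begin{prop}\label{prop:peaks}
Put $\theta=1/(6C_1)$. If $\U$ is small enough, the following hold.
\begin{enumerate}
\item There is $N_0$ such that, for every $z$, at most $N_0$ elements $\gamma$ satisfy $\kappa(\gamma z)>\theta$.
\item For every $z$, every $v\in B_z$ decays.
\item The function $\kappa$ is continuous.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Otherwise there are points $z_j$, with representations converging to $\rho_*$, for which the number of such $\gamma$ tends to infinity. Among these choose $\gamma_{j,1},\dots,\gamma_{j,N}$, with $N=2d-1$, whose mutual distances tend to infinity. After passing to a subsequence, $\gamma_{j,i}z_j\to w_i$, and there are $v_i\in B_{w_i}$ with $|v_i|\geq\theta$. The representation of $w_i$ is $\rho_*$, so $v_i$ decays.

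Use \eqref{eq:approx} to approximate $v_i$ at $\gamma_{j,i}z_j$, and apply $\gamma_{j,i}^{-1}$. This gives $v_{j,i}\in T_{z_j}$ with
\[|\gamma_{j,i}v_{j,i}|\to|v_i|\geq\theta,\qquad|\gamma_{j,l}v_{j,i}|\to0\quad(l\neq i).\]
For large $j$ these $N$ vectors are independent over $\R$: given a relation, apply $\gamma_{j,l}$, where $l$ is the index of the largest coefficient. But $\dim_\R T_{z_j}<N$.

(2) Suppose that $\ell=\limsup|\gamma v|>0$. Choose $\gamma_j\to\infty$ with $\gamma_jz\to w$ and $\gamma_jv\to v_\infty$, where $|v_\infty|=\ell$. Then $\|v_\infty\|=\ell$, and (1) gives $\limsup|\gamma v_\infty|\leq\theta\ell$. Apply Lemma \ref{lem:transplant} at $w$ with $\varepsilon=2\theta\ell$. For large $j$ we obtain $v_j\in B_{\gamma_jz}$ with $|v_j|\geq2\ell/3$ and $\|v_j\|\leq4\ell/3$. So $\kappa(\gamma_jz)\geq1/2$ for infinitely many $\gamma_j$, contradicting (1).

(3) The condition $\|v\|\leq1$ is closed in $(z,v)$, so $\kappa$ is upper semicontinuous. It is lower semicontinuous by (2) and \eqref{eq:approx}.
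\end{proof}

\subsection{The vector field}

For $z=(\rho,u,P)$ and $z'=(\rho,u,P')$, Robbin's metric is
\[\dd(z,z')=\sup\nolimits_\gamma|\rho(\gamma)P-\rho(\gamma)P'|.\]
It is bounded and $\Gamma$-invariant.

\begin{prop}\label{prop:field}
There is a continuous map $z\mapsto X(z)\in T_z$ such that $X(\gamma z)=\gamma*X(z)$, and such that $|X(z)-X(z')|\leq c\,\dd(z,z')$ whenever $z$ and $z'$ have the same $\rho$ and $u$.
\end{prop}

\begin{proof}
\emph{Step 1: definition.}
Let $A_z$ be the set of $v\in T_z$ for which $\gamma*v$ is bounded. The affine case of Proposition \ref{prop:shadow}, with $\sigma=0$, gives $X_0\in A_z$ with $\sup|\gamma*X_0|\leq c$. Thus $A_z=X_0+B_z$.

Put $\psi=\max(\kappa-\frac12,0)$. For each $z$, at most $N_0$ of the numbers $\psi(\gamma z)$ are nonzero. A nonzero $v\in B_z$ decays, so $|\gamma v|=\|v\|$ for some $\gamma$, and then $\kappa(\gamma z)=1$. Hence
\begin{equation}\label{eq:coercive}
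\sum\nolimits_\gamma\psi(\gamma z)\,|\gamma v|^2\geq\tfrac12\|v\|^2\qquad(v\in B_z).
\end{equation}
It follows that there is a unique $X(z)\in A_z$ with
\begin{equation}\label{eq:orth}
\sum\nolimits_\gamma\psi(\gamma z)\,\langle\gamma*X(z),\gamma v\rangle=0\qquad\text{for all }v\in B_z,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the Euclidean scalar product. Uniqueness implies equivariance. Taking $v=X(z)-X_0$ in \eqref{eq:coercive} and \eqref{eq:orth} gives $\frac12\|v\|^2\leq cN_0\|v\|$. Therefore $\sup_\gamma|\gamma*X(z)|\leq c$.

\smallskip\noindent\emph{Step 2: continuity.}
Let $z_j\to z$, and let $X_\infty$ be the limit of a subsequence of $X(z_j)$. By the last bound, $X_\infty\in A_z$. Given $v\in B_z$, choose $v_j$ as in \eqref{eq:approx}. Given $\varepsilon>0$, choose a finite set $F$ outside which $\psi(\gamma z)=0$ and $|\gamma v|<\varepsilon$.

Consider \eqref{eq:orth} for $z_j$ and $v_j$. The terms with $\gamma\in F$ converge to the corresponding terms for $X_\infty$ and $v$. At most $N_0$ other terms are nonzero, and for large $j$ each has modulus at most $c\varepsilon$. Letting $\varepsilon\to0$, we see that $X_\infty$ satisfies \eqref{eq:orth}. So $X_\infty=X(z)$.

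\smallskip\noindent\emph{Step 3: the Lipschitz estimate.}
Write $\dd=\dd(z,z')$. The projections $\Pi$ and the actions of the generators depend smoothly on the point of $\PP(V)$, uniformly on $Z$. So for $v\in B_z$, the vectors $\sigma(\gamma)=\Pi_{\gamma z'}(\gamma v)$ satisfy
\[|\sigma(\gamma)-\gamma v|\leq c\dd\|v\|,\qquad|\sigma(a\gamma)-a\sigma(\gamma)|\leq c\dd\|v\|.\]
Proposition \ref{prop:shadow} gives $v'\in B_{z'}$ with
\begin{equation}\label{eq:transport}
\sup\nolimits_\gamma|\gamma v'-\gamma v|\leq c\dd\|v\|.
\end{equation}
The roles of $z$ and $z'$ can be exchanged. It follows that $|\kappa(z)-\kappa(z')|\leq c\dd$, and by invariance of $\dd$ that $|\psi(\gamma z)-\psi(\gamma z')|\leq c\dd$ for all $\gamma$. The affine version of the same argument gives $Y\in A_{z'}$ with $\sup|\gamma*Y-\gamma*X(z)|\leq c\dd$.

Put $w'=Y-X(z')\in B_{z'}$, and let $w\in B_z$ approximate $w'$ as in \eqref{eq:transport}. By \eqref{eq:coercive} at $z'$, and \eqref{eq:orth} at both points,
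\[\tfrac12\|w'\|^2\leq\sum_\gamma\Big(\psi(\gamma z')\langle\gamma*Y,\gamma w'\rangle-\psi(\gamma z)\langle\gamma*X(z),\gamma w\rangle\Big).\]
At most $2N_0$ terms are nonzero, and each is at most $c\dd\|w'\|$. Hence $\|w'\|\leq c\dd$, and $|X(z)-X(z')|\leq|X(z)-Y|+|w'|\leq c\dd$.
\end{proof}

\subsection{Nearby representations}

\begin{thm}\label{thm:stability}
Let $\rho_*$ be Hitchin. For $\rho$ near $\rho_*$ in $\Hom(\Gamma,PSL(d,\K))$ there is a homeomorphism $h_\rho$ of $\PP(\K^d)$, depending continuously on $\rho$, such that $h_{\rho_*}=\mathrm{id}$ and $h_\rho\circ\rho_*(\gamma)=\rho(\gamma)\circ h_\rho$ for all $\gamma$.
\end{thm}

\begin{proof}
The representation $\rho_*$ is irreducible and contains elements with distinct real eigenvalues, so its centralizer is trivial. Hence the space of homomorphisms is a manifold near $\rho_*$ \cite{Gol}. In a small chart, join $\rho_*$ to $\rho$ by the radial path $\rho_s$, for $s\in[0,1]$. Then $\rho_s\in\U$ and $|u_s(a)|\leq1$ for $a\in\Sigma$. Consider the equation
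\[\dot P_s=X(\rho_s,u_s,P_s).\]
By Peano's theorem and compactness, every initial condition at any time has a solution on $[0,1]$. By \eqref{eq:derivative} and equivariance, if $P_s$ is a solution then so is $\rho_s(\gamma)P_s$.

Let $P_s$ and $P'_s$ be solutions, and put $\Delta(s)=\sup_\gamma|\rho_s(\gamma)P_s-\rho_s(\gamma)P'_s|$. This function is Lipschitz because $X$ is bounded. Apply Proposition \ref{prop:field} to each pair of solutions $\rho_s(\gamma)P_s$ and $\rho_s(\gamma)P_s'$, integrate, and take the supremum over $\gamma$. We obtain
\[\Delta(s)\leq\Delta(s_0)+c\,\Big|\int_{s_0}^s\Delta(r)\,dr\Big|.\]
By Gronwall's inequality, two solutions that agree at one time are equal.

Uniqueness and the Arzel\`a--Ascoli theorem imply that solutions depend continuously on the initial point and on $\rho$. So $h_\rho(P_0)=P_1$ defines a homeomorphism that depends continuously on $\rho$. It is equivariant because $\rho_s(\gamma)P_s$ is the solution starting at $\rho_*(\gamma)P_0$. For $\rho=\rho_*$ we have $u_s=0$ and $X=0$, so $h_{\rho_*}=\mathrm{id}$.
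\end{proof}

\begin{thm}\label{thm:conj}
A representation $\rho:\Gamma\to PGL(d,\R)$ is Hitchin if and only if some homeomorphism $h$ of $\PP(\K^d)$ conjugates $\rho_0$ to $\rho$. Every such $h$ sends $H_t$ onto $H^\rho_t$ and preserves divisors.
\end{thm}

\begin{proof}
By Theorem \ref{thm:stability}, the topological conjugacy class of the action is locally constant among Hitchin representations. This gives one implication.

Conversely, let $h$ be given, and let $\gamma\neq1$. The map $\rho_0(\gamma)$ has an attracting fixed point whose basin is the complement of $H_{\gamma^-}$. Thus $\rho(\gamma)$ also has an attracting fixed point. In an affine chart centered there, $\rho(\gamma)^k$ has the form $y\mapsto B^ky/(1+\alpha_k(y))$, with $B$ invertible and $\alpha_k$ linear. These maps converge uniformly to $0$ on a ball. For large $k$ the denominators do not vanish on this ball, so the $\alpha_k$ are bounded and $B^k\to0$. Hence $\rho(\gamma)$ has a unique eigenvalue of largest modulus, which is simple and therefore real. The complement $h(H_{\gamma^-})$ of the basin is then a hyperplane defined over $\R$.

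The points $\gamma^-$ are dense. So every $h(H_t)$ is a hyperplane defined over $\R$, and Lemma \ref{lem:guichard} applies to this family. Thus $\rho$ is Hitchin and $h(H_t)=H_t^\rho$. It follows that $h$ matches the subspaces $\PP(V_D)$ of $\rho_0$ and $\rho$ for simple $D$, and by continuity for all $D$.
\end{proof}

Theorems \ref{thm:stability} and \ref{thm:conj} together give Theorem \ref{thm:B}.

\section{Straight structures and their holonomy}\label{sec:hol}

From now on $\K=\R$ and $d\geq5$.

\begin{prop}\label{prop:exist}
Let $\rho$ be Hitchin, and let $h$ conjugate $\rho_0$ to $\rho$. Then $h\circ\delta$ defines a straight structure on $M_d$ with holonomy $\rho\circ p$. For even $d$, it is isomorphic to $\rho(\Gamma)\backslash\Omega_\rho$.
\end{prop}

\begin{proof}
The map $h\circ\delta$ is a $\rho$-equivariant local homeomorphism. By Theorem \ref{thm:conj} it sends $W_t$ into $H^\rho_t$, and for even $d$ we have $h(\Omega_{\rho_0})=\Omega_\rho$.
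\end{proof}

\begin{thm}\label{thm:hol}
The holonomy of a straight structure on $M_d$ is $\rho\circ p$, where $\rho$ is Hitchin. Its developing map descends to $\hM$ and sends $W_t$ into $H_t^\rho$.
\end{thm}

\begin{proof}
Let $\eta(t)$ be the hyperplane into which $W_t$ develops. It is unique, by invariance of domain. Hence $\eta$ is equivariant with respect to $p$ and the holonomy. It is continuous because, when $t_j\to t$, each point of $W_t$ is a limit of points of $W_{t_j}$.

\smallskip\noindent\emph{Step 1.}
Let $\Theta$ be the set of divisors of degree $d-1$ with at least $d-2$ distinct points. For $D\in\Theta$, let $P_D$ be the form with divisor $D$. Since $d\geq5$, it belongs to $\delta(\hM)$. Composing a local inverse of $\delta$ with a branch of the developing map, we obtain an open embedding $\phi$ of a neighborhood of $P_D$ into $\RP^{d-1}$. It sends each $H_t$ into $\eta(t)$, and its restriction to $H_t$ is open as a map to $\eta(t)$.

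If $D=t_1+\dots+t_{d-1}$ is simple, then $P_D$ is the only point of $\bigcap H_{t_i}$. So $\phi(P_D)$ is an isolated point of $\bigcap\eta(t_i)$, and this intersection is a single point $q(D)$. In particular, any $d-1$ of the hyperplanes $\eta(t)$ are independent.

Simple divisors are dense in $\Theta$. Therefore the local maps $D\mapsto\phi(P_D)$ agree on their overlaps. They extend $q$ to a continuous, locally injective map $q:\Theta\to\RP^{d-1}$.

\smallskip\noindent\emph{Step 2.}
Suppose that $\eta(t_1),\dots,\eta(t_d)$ have a common point, with the $t_i$ distinct. Put $E=t_1+\dots+t_{d-2}$. The map $q_E(t)=q(E+t)$ goes from the circle to the projective line $\eta(t_1)\cap\dots\cap\eta(t_{d-2})$. It is locally injective, so it is a covering. It has more than one sheet, because $q_E(t_{d-1})=q_E(t_d)$.

Hence there is $s\neq t_1$ with $q_E(s)=q_E(t_1)$. Choose sequences $r_j\to t_1$ and $s_j\to s$, avoiding the points of $E$, with $r_j\neq s_j$ and $q_E(r_j)=q_E(s_j)$. This common value lies on the hyperplanes $\eta(t_1),\dots,\eta(t_{d-2})$, $\eta(r_j)$ and $\eta(s_j)$. Therefore
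\[q(E+s_j)=q(E-t_1+r_j+s_j).\]
These two divisors are distinct, and both converge to $E+s\in\Theta$. This contradicts the local injectivity of $q$.

\smallskip\noindent\emph{Step 3.}
So any $d$ of the $\eta(t)$ are independent. The holonomy of an element of $\ker p$ fixes all of them, hence it fixes a projective frame of the dual space and is trivial. Thus the holonomy is $\rho\circ p$ for some $\rho:\Gamma\to PGL(d,\R)$, and Lemma \ref{lem:guichard} concludes the proof.
\end{proof}

\section{Domains of discontinuity and developing image}\label{sec:dev}

Let $\dev:\hM\to\RP^{d-1}$ be the developing map of a straight structure, with holonomy $\rho\circ p$. Let $h$ conjugate $\rho_0$ to $\rho$, and put $f=h^{-1}\circ\dev$. This is a $\rho_0$-equivariant local homeomorphism with $f(W_t)\subset H_t$. So every real root of $\delta(m)$ is a root of $f(m)$. We call these roots of $f(m)$ \emph{true}, and its other real roots \emph{extra}. Our aim is to show that there are no extra roots.

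\subsection{True and extra roots}

Consider the closed subsets of $\hM\times\RP^1$
\[I_0=\{(m,t)\mid\delta(m)\in H_t\}\ \subset\ I=\{(m,t)\mid f(m)\in H_t\}.\]
Both are locally homeomorphic to the manifold $\{(P,t)\mid P\in H_t\}$. By invariance of domain, $I_0$ is open in $I$. Hence $I_0$ and $I_1=I\setminus I_0$ are both open and closed in $I$. This has three consequences.
\begin{itemize}
\item[(R1)] A root followed continuously along a path stays true or stays extra. The set of points with an extra root is closed.
\item[(R2)] A true root has the same multiplicity in $f(m)$ as in $\delta(m)$. Indeed, the multiplicity is the largest number of distinct real roots into which it splits under small perturbations, and $I=I_0$ near a true root. In particular, the number of extra roots, counted with multiplicity, is even.
\item[(R3)] Fix a continuous equivariant map $\pi:\hM\to\HH^2$. It is proper, since $M_d$ is compact. There is $R$ such that $\pi(m)$ is within distance $R$ of every geodesic joining a true root of $f(m)$ to an extra root. Indeed, the triples $(m,t,s)$ with $(m,t)\in I_0$ and $(m,s)\in I_1$ form a closed, hence cocompact, invariant set on which $t\neq s$.
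\end{itemize}

\begin{lem}\label{lem:tworoots}
If $\delta(m)$ has at least two real roots, counted with multiplicity, then $f(m)$ has no extra root.
\end{lem}

\begin{proof}
Suppose it has one. By (R2) it has at least two, with multiplicity. Since $f$ is open, we can perturb $m$ so that $f(m)$ has distinct true roots $t_1,t_2$ and distinct extra roots $s_1,s_2$. Among these four points, one of the two neighbors of $s_1$ on the circle is true. So we may assume that a closed arc $J$ from $s_1$ to $t_1$ contains neither $t_2$ nor $s_2$.

Move the root $s_1$ along $J$ until it reaches $t_1$, keeping the complementary factor of $f(m)$ fixed. Lift this path by $f$, starting at $m$, as far as possible. Along the lift, $t_1$ and $t_2$ are true, while $s_2$ and the moving root are extra. By (R3), the image of the lift under $\pi$ stays within distance $R$ of the convex hull of $J$, and within distance $R$ of the geodesic from $t_2$ to $s_2$. These two sets have no common ideal point. Hence the lift stays in a compact set, and it is defined up to the end of the path. There, $t_1$ is both true and extra, which is impossible.
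\end{proof}

For odd $d$, the form $\delta(m)$ has even degree and a real root, so the lemma applies to every $m$. For even $d$, we still have to treat the forms with a single real root.

\subsection{Forms with one real root}

\begin{lem}\label{lem:lifting}
A path $\beta:[0,1]\to\RP^{d-1}$ along which the divisor is constant lifts by $f$, starting from any preimage of $\beta(0)$.
\end{lem}

\begin{proof}
Let $\tilde\beta$ be a lift on $[0,r)$. It suffices to extend it to $r$. Choose $r_j\to r$ and $\gamma_j\in\Gamma$ such that $\gamma_j\tilde\beta(r_j)$ converges to a point $m$. If $(\gamma_j)$ has a constant subsequence, then $\tilde\beta$ has an accumulation point at $r$, and it extends. Otherwise, let $O$ be an open neighborhood of $m$ on which $f$ is injective. By Lemma \ref{lem:contraction}, $\gamma_j\beta([0,1])\subset f(O)$ for large $j$. Then $\gamma_j^{-1}\circ(f|_O)^{-1}\circ\gamma_j\circ\beta$ is a lift of the whole path, and it agrees with $\tilde\beta$ at $r_j$.
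\end{proof}

\begin{lem}\label{lem:oneroot}
Let $d=2n\geq6$. If $P\in\hM$ has exactly one real root, counted with multiplicity, then $f(P)$ has no extra root.
\end{lem}

\begin{proof}
Choose a coordinate in which the root is $\infty$. The forms having $\infty$ as a simple root make up the affine space $A$ of monic polynomials of degree $e=d-2$. Let $\mathcal C\subset A\cap\hM$ be the convex open set of positive polynomials. We must show that $f(\mathcal C)\subset\mathcal C$. By (R2), $f$ restricts to a local homeomorphism $f_A:A\cap\hM\to A$, and $f_A^{-1}(\mathcal C)\subset\mathcal C$.

\smallskip\noindent\emph{Step 1.}
Put $Y=\partial\mathcal C\setminus K$, where the boundary is taken in $A$. We claim that $Y$ is connected and $f(Y)=Y$. The boundary $\partial\mathcal C$ is the graph of a continuous function on $\R^{e-1}$, which gives the constant coefficient in terms of the others. A polynomial in $\partial\mathcal C\cap K$ has a root of even multiplicity at least $n\geq3$, hence at least $4$. So $\partial\mathcal C\cap K$ has dimension at most $e-3$, and $Y$ is a connected manifold.

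Let $G\subset\hM$ be the closed invariant set of forms with at least three real roots, counted with multiplicity. By Lemma \ref{lem:tworoots} and (R1), $f$ preserves divisors on a neighborhood of $G$. So $f$ maps $G$ to $\hM$, and this map is proper, since $\Gamma$ acts properly and cocompactly on both. Now $Y\subset G$, and membership in $Y$ depends only on the divisor. Therefore $f:Y\to Y$ is proper and open, hence onto.

\smallskip\noindent\emph{Step 2.}
By Lemma \ref{lem:lifting}, paths in $\mathcal C$ lift by $f$. By (R1) and (R2), a lift that starts in $A$ stays in $A$. So $f_A^{-1}(\mathcal C)\to\mathcal C$ is a covering, and each of its components maps homeomorphically onto $\mathcal C$.

Each $y\in Y$ has a convex open neighborhood $O_y$ in $A\cap\hM$ on which $f$ is injective and preserves divisors. The convex set $O_y\cap\mathcal C$ lies in one component of $f_A^{-1}(\mathcal C)$. This component is locally constant in $y$. As $Y$ is connected, it is the same component $\mathcal C'\subset\mathcal C$ for all $y$.

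\smallskip\noindent\emph{Step 3.}
Let $Q\in\mathcal C\setminus\mathcal C'$ be a limit of points $Q_j\in\mathcal C'$. Then $f(Q)\in\partial\mathcal C$. Suppose that $f(Q)\in Y$, and write $f(Q)=f(y)$ with $y\in Y$. For large $j$ we have $f(Q_j)=f(y_j)$, with $y_j\in O_y$ and $y_j\to y$. Since $f$ preserves divisors on $O_y$, we get $y_j\in O_y\cap\mathcal C\subset\mathcal C'$. Hence $y_j=Q_j$ and $Q=y$, which is absurd.

So the frontier of $\mathcal C'$ in $\mathcal C$ is contained in $f_A^{-1}(K)$. This closed set has codimension $n-1\geq2$, so its complement in $\mathcal C$ is connected and dense. It follows that $\mathcal C'$ is dense in $\mathcal C$. Thus $f(\mathcal C)$ is an open subset of $A$ contained in $\overline{\mathcal C}$. By convexity, it is contained in $\mathcal C$.
\end{proof}

\subsection{Comparison theorem}

\begin{thm}\label{thm:unique}
Let $d\geq5$. Every straight structure with holonomy $\rho\circ p$ is equivalent to the structure $h\circ\delta$ of Proposition \ref{prop:exist}.
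\end{thm}

\begin{proof}
By Lemmas \ref{lem:tworoots} and \ref{lem:oneroot} and by (R2), $\dv f(m)=\dv\delta(m)$ for all $m$. Define $g(P)=f(P)$ for even $d$, and $g(t,P)=(t,f(t,P))$ for odd $d$. Then $g$ is an equivariant local homeomorphism $\hM\to\hM$, and $f=\delta\circ g$. It is proper because $M_d$ is compact, so it is a covering of the connected manifold $\hM$.

A form with $d-1$ distinct real roots is determined by its divisor. So a point of $\hM$ lying over such a form is its own unique preimage, and $g$ is a homeomorphism. It preserves each wall, and $\dev=h\circ\delta\circ g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{cor:A}]
The map $\mathrm{hol}$ is well defined by Theorem \ref{thm:hol}, surjective by Proposition \ref{prop:exist}, and injective by Theorem \ref{thm:unique}. It is continuous, since the holonomy depends continuously on the developing map. If $h$ conjugates $\rho_0$ to $\rho_*$, then near $\rho_*$ the inverse of $\mathrm{hol}$ is given by $\rho\mapsto h_\rho\circ h\circ\delta$. This is continuous by Theorem \ref{thm:stability}. The identification with the Guichard--Wienhard structure is in Proposition \ref{prop:exist}. The corollary now follows from Lemma \ref{lem:local}.
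\end{proof}

\end{document}
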